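\documentclass{report}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{question}[theorem]{Question}
\newtheorem{convention}[theorem]{Convention}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{terminology}[theorem]{Terminology}
\newtheorem{notation}[theorem]{Notation}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\NN}{\mathbb{N}}
\DeclareMathOperator{\QI}{QI}

\title{Thompson's Groups are not Quasi-Isometrically Rigid}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We show that none of Thompson's groups $F$, $T$ and $V$ is quasi-isometrically rigid. If $G$ is one of these groups and $K$ is any finite group, then $G$ is bi-Lipschitz equivalent to the permutational wreath product $K\wr_D G$, where $D$ is the set of dyadic rationals in $[0,1)$.

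Our tool is the \emph{stalk diagram}, which resembles the forest construction of Belk and Brown, applied at every dyadic point at once. Beneath each dyadic point we find an infinite sequence of small subdiagrams, called \emph{dials}, whose settings can be changed independently. Moving every setting one place down the sequence makes room for a lamp.

It follows that the quasi-isometry class of each Thompson group contains infinitely many groups, no two of which are virtually isomorphic. It also follows that a finitely presented simple group can be quasi-isometric to a group with an infinite abelian normal subgroup, and that Thompson's groups have uncountably many quasi-isometries that do not come from commensurations.
\end{abstract}

\tableofcontents

\chapter{The Rigidity Problem}

In section 1 we recall the three Thompson groups and define their lamplighter groups. In section 2 we describe the rigidity problem, review the related work, and state the main theorem.

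The proof occupies chapters 2 through 4. It uses nothing beyond the standard facts listed in section 1.

\section{Thompson's Groups and Their Lamplighters}

An \emph{address} is a finite word $\alpha$ in the letters $0$ and $1$. Let $t_\alpha$ be the number with binary expansion $0.\alpha$, and let:
\begin{equation*}
I_\alpha=\bigl[t_\alpha,\;t_\alpha+2^{-|\alpha|}\bigr)
\end{equation*}
We write $\iota_\alpha$ for the increasing affine bijection $[0,1)\to I_\alpha$. The numbers $t_\alpha$ make up the set $D$ of dyadic rationals in $[0,1)$.

Suppose that $I_{\alpha_1},\ldots,I_{\alpha_n}$ and $I_{\beta_1},\ldots,I_{\beta_n}$ are two partitions of $[0,1)$. There is a unique bijection $x$ of $[0,1)$ such that:
\begin{equation*}
x\circ\iota_{\alpha_i}=\iota_{\beta_i}\qquad(1\leq i\leq n)
\end{equation*}
These bijections form the group $V$. Those that preserve the cyclic order form $T$, and those that preserve the linear order form $F$.

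We need the following facts, all of which can be found in \cite{CFP}. The three groups are finitely generated. The group $F$ is torsion-free and acts transitively on $D\setminus\{0\}$. The groups $T$ and $V$ are simple.

\begin{convention}
The letter $G$ always denotes one of $F$, $T$ and $V$. The product $gx$ means $g\circ x$, and edges in Cayley graphs correspond to right-multiplication. We let $\NN=\{1,2,3,\ldots\}$.
\end{convention}

\begin{definition}
Let $K$ be a finite group. The \emph{lamplighter group} $K\wr_D G$ consists of all pairs $(\lambda,g)$, where $g\in G$ and $\lambda\colon D\to K$ has finite support. The product is:
\begin{equation*}
(\lambda,g)(\mu,x)=\bigl(\lambda\cdot(\mu\circ g^{-1}),\;gx\bigr)
\end{equation*}
\end{definition}

Fix a finite symmetric generating set for $G$. Every $G$-orbit in $D$ contains $0$ or $1/2$, so $K\wr_D G$ is generated by the following finitely many elements:
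\begin{enumerate}
\item The elements $(1,x)$, where $x$ is a generator of $G$. Right-multiplication by one of these takes $(\lambda,g)$ to $(\lambda,gx)$.
\item The elements $(\mu,1)$, where $\mu$ is supported on $\{0,1/2\}$. Right-multiplication by one of these changes the lamps at $g(0)$ and $g(1/2)$.
\end{enumerate}
We use this generating set throughout.

\section{Quasi-Isometric Rigidity}

Two finitely generated groups are \emph{virtually isomorphic} if they have finite-index subgroups that become isomorphic after factoring out finite normal subgroups. Such groups are always quasi-isometric.

\begin{definition}
A finitely generated group is \emph{quasi-isometrically rigid} if every finitely generated group quasi-isometric to it is virtually isomorphic to it.
\end{definition}

\begin{question}
Are Thompson's groups quasi-isometrically rigid?
\end{question}

Much is known about the large-scale geometry of these groups. Burillo \cite{Bur} and Burillo, Cleary and Stein \cite{BCS} constructed many quasi-isometric embeddings involving $F$ and its relatives. Burillo, Cleary and R\"over \cite{BCR} determined the abstract commensurator of $F$ and showed that it embeds in the quasi-isometry group. The Dehn functions of $F$ and $T$ are quadratic, by theorems of Guba \cite{Guba} and Migliorini \cite{Mig}. However, we know of no example in the literature of a finitely generated group that is quasi-isometric to $F$ or $T$ without being virtually isomorphic to it.

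We shall prove the following:

\begin{theorem}\label{main}
Let $G$ be $F$, $T$ or $V$, and let $K$ be any finite group. Then there is a bi-Lipschitz bijection:
\begin{equation*}
\Phi\colon K\wr_D G\longrightarrow G
\end{equation*}
\end{theorem}

This answers the question in the negative for all three groups (see corollary \ref{notrigid}).

The closest earlier results concern wreath products. Erschler \cite{Dyu} observed that replacing the lamp group with a bi-Lipschitz equivalent group does not change the quasi-isometry type of a wreath product. Her argument cannot remove a finite lamp group, or even change its order. Le Boudec \cite{LeB} found finitely generated simple groups that are quasi-isometric to lamplighters over free groups, by realizing them as lattices in a locally compact group. His examples are not finitely presented.

For ordinary lamplighters $K\wr H$, the primes dividing $|K|$ are often visible in the geometry. This was proved by Eskin, Fisher and Whyte \cite{EFW} for $H=\ZZ$, and by Genevois and Tessera \cite{GeTe} for $H$ finitely presented and one-ended. Theorem \ref{main} says that the geometry of $K\wr_D G$ does not even detect whether $K$ is trivial.

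\chapter{Stalk Diagrams}

The forest diagrams of Belk and Brown \cite{Belk,BeBr} are obtained by deleting the outer stalks of a binary tree. What remains is a list of smaller trees, and the generators of $F$ change this list only near a pointer. In this chapter we delete \emph{every} left stalk. The result is one list for each dyadic point, and the generators act only at the ends of a few of these lists.

The heights defined below are closely related to the exponents of the normal form, which Belk reads off from left stalks in \cite[section 2.4]{Belk}. Kaimanovich \cite{Kai} has used configurations of slopes to compare random walks on $F$ with random walks on lamplighter groups.

\section{Trees and Heights}

It is convenient to work with trees that never need to be expanded or reduced.

\begin{definition}
A \emph{standard tree} is one of the maps $\iota_\beta$. A \emph{tree} is an injection $u\colon[0,1)\to[0,1)$ such that $u\circ\iota_\alpha$ is standard for all sufficiently long addresses $\alpha$. The tree:
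\begin{equation*}
u_\alpha=u\circ\iota_\alpha
\end{equation*}
is the \emph{node} of $u$ at the address $\alpha$. The point $u(0)\in D$ is the \emph{base} of $u$.
\end{definition}

One should picture $u$ as an infinite binary tree, with left child $u_0$ and right child $u_1$. The elements of $V$ are exactly the surjective trees.

\begin{notation}
If $u$ and $v$ are trees with disjoint images, let $u\wedge v$ be the tree with left child $u$ and right child $v$. We also write:
\begin{equation*}
A[Y_1,\ldots,Y_k]=\bigl(\cdots((A\wedge Y_1)\wedge Y_2)\cdots\bigr)\wedge Y_k
\end{equation*}
When $k=0$, this is just $A$.
\end{notation}

\begin{observation}\label{rebracket}
Let $g\in V$, and suppose that the node $g_\beta$ is a bracketed $\wedge$-product of trees $U_1,\ldots,U_k$. If we replace this node with a different bracketing of the same sequence, the result is $gf$ for some $f\in F$. The element $f$ fixes every point outside the interior of $I_\beta$, and depends only on $\beta$ and the two patterns of brackets.
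\end{observation}

Indeed, if $U_i$ has old address $\beta\gamma_i$ and new address $\beta\delta_i$, then $f$ sends $I_{\beta\delta_i}$ affinely onto $I_{\beta\gamma_i}$. Here and below, the \emph{interior} of $I_\beta$ means $I_\beta\setminus\{t_\beta\}$.

The \emph{stalk} of a tree $u$ is the sequence of nodes $u,u_0,u_{00},\ldots$. These are the nodes of $u$ that have the same base as $u$. Although a stalk is infinite, we can use slopes to measure how tall it is.

\begin{definition}
For $p\in D$, let $k(p)$ be the least $k\geq 0$ such that $2^kp$ is an integer. The \emph{height} of a tree $u$ with base $p$ is the integer:
\begin{equation*}
h(u)=k(p)+\log_2u'(0)
\end{equation*}
where $u'$ is the right-hand derivative.
\end{definition}

\begin{observation}\label{heights}
We have $h(u\wedge v)=h(u)+1$. The right child of a standard tree has height $0$.
\end{observation}

The first statement holds because $(u\wedge v)(t)=u(2t)$ near $0$. For the second, $\iota_{\beta1}$ has slope $2^{-|\beta|-1}$, and $k(t_{\beta1})=|\beta|+1$.

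\section{Stalk Diagrams for Elements of $V$}

Let $g\in V$ and $p\in D$. There is a unique address $\alpha$ that is empty or ends in $1$, and that satisfies $g(t_\alpha)=p$. We call the node $g_\alpha$ the \emph{top} of $p$, and denote it by $g^p$. The nodes of $g$ with base $p$ are exactly the nodes on the stalk of $g^p$.

\begin{definition}
With this notation, the \emph{list} of $p$ is the left-infinite sequence:
\begin{equation*}
L_g(p)=(\ldots,q_3,q_2,q_1)
\end{equation*}
where $q_j$ is the base of the node at $\alpha0^{j-1}1$. The \emph{height} of $p$ is $h(g^p)$. The \emph{stalk diagram} of $g$ consists of the \emph{root} $g(0)$ together with all of the lists $L_g(p)$.
\end{definition}

Thus $L_g(p)$ records, from left to right, the forest that is left when we delete the stalk of $g^p$.

\begin{example}
For the identity, every point has height $0$, and the list of $p$ has entries:
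\begin{equation*}
q_j=p+2^{-k(p)-j}
\end{equation*}
For the generator $x_0=(\iota_0\wedge\iota_{10})\wedge\iota_{11}$ of $F$, only two lists are different:
\begin{equation*}
L_{x_0}(0)=\bigl(\ldots,\tfrac18,\tfrac14,\tfrac12,\tfrac34\bigr)
\qquad
L_{x_0}\bigl(\tfrac12\bigr)=\bigl(\ldots,\tfrac{17}{32},\tfrac9{16},\tfrac58\bigr)
\end{equation*}
The points $0$ and $1/2$ have heights $1$ and $-1$, respectively.
\end{example}

\begin{proposition}\label{diagram}
Let $g\in V$. Then:
\begin{enumerate}
\item The stalk diagram of $g$ determines $g$.
\item Each point of $D$ other than the root appears exactly once among the entries of all the lists. The root does not appear.
\item All but finitely many points have height $0$.
\end{enumerate}
\end{proposition}

\begin{proof}
An address ending in $1$ can be written uniquely as $\alpha0^{j-1}1$, where $\alpha$ is empty or ends in $1$. This proves (2). It also shows, by induction on the number of $1$'s in an address, that the diagram determines $g$ on $D$. Since $g$ is continuous from the right, (1) follows.

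For all but finitely many $p$, the top of $p$ is the right child of a standard node. Statement (3) therefore follows from observation \ref{heights}.
\end{proof}

\section{The Action of the Generators}

Suppose that $x\in V$ is given by $x\circ\iota_{\alpha_i}=\iota_{\beta_i}$. For every $g\in V$ and every address $\gamma$, we have:
\begin{equation}\label{match}
(gx)_{\alpha_i\gamma}=g_{\beta_i\gamma}
\end{equation}
So right-multiplication by $x$ takes $g$ apart into the trees $g_{\beta_i}$ and then reassembles them, without disturbing anything inside them.

\begin{example}
If $g=A\wedge(B\wedge C)$, then $gx_0=(A\wedge B)\wedge C$. To describe this on the stalk diagram, let $p$ be the root, and let $b$ be the last entry in the list of $p$. Then $x_0$ removes the last entry from the list of $b$, and appends it to the list of $p$.
\end{example}

\chapter{Dials}

In this chapter we find infinitely many independent coordinates with values in $\ZZ/m$ on each Thompson group. They are defined in section 1. In section 2 we show that any one of them can be changed without affecting the others.

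The integer $m\geq 2$ is fixed throughout. We identify $\ZZ/m$ with $\{0,\ldots,m-1\}$.

\section{Blocks and Dials}

We begin with the case $m=2$, which shows why the definitions take the form that they do.

\begin{example}\label{two}
We would like to store one bit in the choice between:
\begin{equation*}
A[B,C]\qquad\text{and}\qquad A[B\wedge C]
\end{equation*}
Every tree is the $\wedge$-product of its children, so we need a way to tell these two patterns apart. We can do this by requiring $B$ to have even height. The bit is then the parity of the height of the first tree after $A$.

Unfortunately, changing this bit changes the height of the whole tree by one, and that might change another bit higher up. The remedy is to use two such patterns in a row:
\begin{center}
\begin{tabular}{|c|cc|}
\hline\rule{0ex}{2.5ex}
 & setting $0$ & setting $1$\\
\hline\rule{0ex}{2.5ex}
phase $0$ & $A[B,C,B',C']$ & $A[B\wedge C,\,B'\wedge C']$\\
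phase $1$ & $A[B,C,\,B'\wedge C']$ & $A[B\wedge C,\,B',C']$\\
\hline
\end{tabular}
\end{center}
The two trees in each row have heights of the same parity. We therefore leave the phase alone, and store the bit in the setting.
\end{example}

We now turn to general $m$. The \emph{residue} of a tree $Y$ is the number $r\in\{0,\ldots,m-1\}$ that is congruent to $h(Y)$ modulo $m$. There is a unique way to write:
\begin{equation*}
Y=B[C_1,\ldots,C_r]
\end{equation*}
The tree $B$ has residue $0$, and we call it the \emph{core} of $Y$.

\begin{definition}
A \emph{block} is a sequence of $m-r$ trees:
\begin{equation*}
(Y,C_{r+1},\ldots,C_{m-1})
\end{equation*}
where $r$ is the residue of $Y$. The number $r$ is the \emph{reading} of the block. Writing $Y=B[C_1,\ldots,C_r]$, the \emph{contents} of the block is the sequence:
\begin{equation*}
(b,c_1,\ldots,c_{m-1})
\end{equation*}
of bases of $B,C_1,\ldots,C_{m-1}$. The point $b$ is the \emph{leader} of the block.

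A \emph{dial} is a block followed by another block. If the readings are $r$ and $r'$, then the dial has \emph{setting} $r\in\ZZ/m$ and \emph{phase} $r+r'\in\ZZ/m$.
\end{definition}

A dial has between $2$ and $2m$ entries. A sequence of trees begins with at most one dial, and it does begin with a dial if it has at least $2m$ entries.

We can use this to cut up the stalk of any tree $u$. Choose a standard node $S$ on the stalk whose height is divisible by $2m$, and write:
\begin{equation*}
u=S[Y_1,\ldots,Y_k]
\end{equation*}
Starting from the left, cut dials off the sequence $Y_1,\ldots,Y_k$ for as long as possible. We say that $S$ is \emph{complete}, as is each node $S[Y_1,\ldots,Y_i]$ for which $Y_i$ is the last entry of one of these dials.

Suppose we start instead from a lower node $S'$ of the same kind. By observation \ref{heights}, the trees between $S'$ and $S$ all have height $0$. Their number is a multiple of $2m$, so they form a whole number of dials. The different choices of $S$ are therefore compatible, and together they cut up the entire stalk. Since $S$ can be chosen below any given node, we obtain the following:

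\begin{observation}\label{complete}\
\begin{enumerate}
\item Whether a node $v$ is complete depends only on the tree $v$.
\item If $v$ is complete, then $v=A[\delta]$, where $A$ is the next complete node down the stalk and $\delta$ is a dial. In particular, $A$ is at most $2m$ steps below $v$.
\item The highest complete node on the stalk of any tree $u$ is at most $2m-1$ steps below $u$.
\end{enumerate}
\end{observation}

We will not use all of the dials. The nodes above a core must be kept free, since they may be needed by a dial on another stalk.

\begin{definition}
Let $g\in V$. A node of $g$ with base $p$ is \emph{active} if it is complete and lies on the stalk of the core of $g^p$.

Number the active nodes with base $p$ from the top down. The dial $\delta$ at the $j$'th one, as in observation \ref{complete}(2), is called \emph{dial $(p,j)$ of $g$}. Its \emph{address} is the address of this node, and its setting is denoted $s_g(p,j)$.
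\end{definition}

Since the core is at most $m-1$ steps below the top, we have:

\begin{observation}\label{first}
Dial $(p,1)$ lies at most $3m-2$ steps below the top of $p$.
\end{observation}

All of this can be seen in the stalk diagram. Define the \emph{residue} of a point $p$ to be the residue of $g^p$. The list of $p$ then breaks up as:
\begin{equation*}
L_g(p)\;=\;\cdots\;\bigl(\text{dial }(p,2)\bigr)\;\bigl(\text{dial }(p,1)\bigr)\;(\text{remainder})\;(\text{cap})
\end{equation*}
If $p$ has residue $r$, its \emph{cap} consists of the last $r$ entries. Its \emph{remainder} consists of the entries between dial $(p,1)$ and the cap.

\begin{observation}\label{parse}
This decomposition is determined by the list $L_g(p)$, the residue of $p$, and the residues of the entries of the list.
\end{observation}

Specifically, for all large $N$ there is a cut just after the entry $p+2^{-k(p)-2mN-1}$. From there we proceed to the right, and the residue of each leader gives the length of its block.

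By a \emph{leader of $g$} we mean the leader of a block in one of the dials $(p,j)$. If $b$ is such a leader, then the first tree in its block is $g^b$. So the reading $r$ of the block is the residue of $b$, and the cap of $b$ is $(c_1,\ldots,c_r)$. By parts (2) and (3) of proposition \ref{diagram}, it follows that the function:
\begin{equation*}
s_g\colon D\times\NN\longrightarrow\ZZ/m
\end{equation*}
has finite support.

\section{Turning the Dials}

The next definition collects all of the information about $g$ other than the settings.

\begin{definition}
The \emph{skeleton} of an element $g\in V$ consists of:
\begin{enumerate}
\item The root $g(0)$.
\item For each $(p,j)\in D\times\NN$, the phase of dial $(p,j)$ and the contents of its two blocks.
\item The remainder of each point of $D$.
\item The cap of each point that is not a leader of $g$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{determined}
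An element of $V$ is determined by its skeleton and its settings.
\end{lemma}

\begin{proof}
The setting and phase of a dial determine the readings of both its blocks. A block with contents $(b,c_1,\ldots,c_{m-1})$ and reading $r$ contributes the entries $b,c_{r+1},\ldots,c_{m-1}$ to its list, and tells us that $b$ has cap $(c_1,\ldots,c_r)$. The remainders and all the other caps are part of the skeleton. We have therefore recovered the whole stalk diagram, and proposition \ref{diagram} applies.
\end{proof}

Now suppose that dial $(p,j)$ of $g$ has address $\beta$ and readings $r$ and $r'$, so that:
\begin{equation}\label{dialnode}
\begin{aligned}
g_\beta=A\bigl[\,&B[C_1,\ldots,C_r],\;C_{r+1},\ldots,C_{m-1},\\
&B'[C'_1,\ldots,C'_{r'}],\;C'_{r'+1},\ldots,C'_{m-1}\,\bigr]
\end{aligned}
\end{equation}
Given $a\in\ZZ/m$, let $a'=r+r'-a\in\ZZ/m$. To \emph{turn the dial to $a$} is to replace $r$ and $r'$ by $a$ and $a'$ in this expression.

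This is a rebracketing of a sequence of $2m+1$ trees. By observation \ref{rebracket}, the result is $\hat g=gf$, where $f\in F$ is supported in the interior of $I_\beta$.

\begin{proposition}\label{turn}
Let $\hat g$ be obtained from $g$ by turning dial $(p,j)$ to $a$, and let $\beta$ be the address of this dial. Then:
\begin{enumerate}
\item The elements $g$ and $\hat g$ have the same skeleton.
\item We have $s_{\hat g}(p,j)=a$, and all other settings are unchanged.
\item If the address of dial $(q,i)$ of $g$ does not properly extend $\beta$, then dial $(q,i)$ of $\hat g$ has the same address.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $b$ and $b'$ be the bases of $B$ and $B'$. We first determine what happens to the list and residue of each point $q\in D$.

\emph{Case 1}:\quad Suppose that $q$ is not in the image of $g_\beta$, and let $\alpha$ be the address of its top. Then $t_\alpha\notin I_\beta$, so $f$ is the identity on a right-hand neighborhood of $t_\alpha$. Hence the top of $q$ keeps its address and its height. Moreover, none of the points $t_{\alpha0^{i}1}$ lies in the interior of $I_\beta$, for otherwise $\beta$ would be a prefix of $\alpha0^i$, and $t_\alpha$ would lie in $I_\beta$. So the list of $q$ is unchanged.

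\emph{Case 2}:\quad Suppose that $q$ is in the image of $g_\beta$, and $q\neq p,b,b'$. Then $g^q$ is either one of the trees $C_i$ or $C_i'$, or else a right child lying inside one of the $2m+1$ trees of \eqref{dialnode}. In either case it is still a right child after the turn, so $\hat g^q=g^q$.

\emph{Case 3}:\quad Suppose that $q=b$. Its new top is $B[C_1,\ldots,C_a]$, which has residue $a$ and has the same core $B$ as before. Similarly, $b'$ acquires residue $a'$ and keeps the core $B'$.

\emph{Case 4}:\quad Suppose that $q=p$. Since $f$ fixes $t_\beta$, the top of $p$ keeps its address. In the list of $p$, a segment of length $2m-r-r'$ is replaced by a segment of length $2m-a-a'$. The height of $p$ therefore changes by a multiple of $m$, and its residue stays the same.

We conclude that $b$ and $b'$ are the only points whose residues can change. Both before and after the turn, these two points appear only in the list of $p$.

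Next we compare the decompositions of the lists. If $q\neq p,b,b'$, the decomposition is unchanged by observation \ref{parse}. The points $b$ and $b'$ keep their dials and remainders, since they keep their cores. In the list of $p$, the cuts to the left of the new segment are unchanged. The new segment is a dial with readings $a$ and $a'$, so the next cut comes at its right end. From there on the entries and their residues are as before, and the cap has the same length. Hence the rest of the decomposition is unchanged, and the new segment is again dial $(p,j)$.

In particular, the set of leaders is unchanged. Dial $(p,j)$ keeps its phase and contents, and now has setting $a$. Every other dial keeps its entries, and its leaders keep their residues and caps. So it keeps its setting, phase and contents. Finally, the root is unchanged, and only the leaders $b$ and $b'$ can have new caps. This proves (1) and (2).

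For (3), the dials whose addresses do not properly extend $\beta$ are the dials of the points in case 1, together with the dials $(p,i)$ for $i\leq j$. For each of these, the top of the stalk keeps its address, and the part of the list to the right of the dial is unchanged.
\end{proof}

We can now describe all of the elements with a given skeleton:

\begin{theorem}\label{reset}
Let $g\in G$, and let $\sigma\colon D\times\NN\to\ZZ/m$ be any function with finite support. Then there is a unique element $g[\sigma]\in G$ that has the same skeleton as $g$ and has settings $\sigma$.
\end{theorem}

\begin{proof}
The functions $s_g$ and $\sigma$ differ in only finitely many places. Turn the corresponding dials one at a time. By proposition \ref{turn}, the result has the right skeleton and settings, and it lies in $gF\subset G$. Uniqueness is lemma \ref{determined}.
\end{proof}

\chapter{The Quasi-Isometry}

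In this chapter we prove theorem \ref{main}. We define the bijection in section 1, and show in section 2 that it is bi-Lipschitz. Section 3 contains the consequences for rigidity, and section 4 lists some questions that remain.

\section{Hiding the Lamps}

We may assume that $K$ is nontrivial. Let $m=|K|$, and identify $K$ with $\ZZ/m$ as a set, in such a way that the identity corresponds to $0$.

The idea is that of Hilbert's hotel. Beneath each point $p$, we pass the setting of every dial to the dial below it. The first dial is then free to hold the lamp at $p$.

\begin{definition}
Given $(\lambda,g)\in K\wr_D G$, let $\Phi(\lambda,g)=g[\sigma]$, where:
\begin{equation}\label{down}
\sigma(p,1)=\lambda(p)\qquad\text{and}\qquad\sigma(p,j+1)=s_g(p,j)
\end{equation}
Given $g\in G$, let $\Psi(g)=(\lambda,g[\sigma])$, where:
\begin{equation}\label{up}
\lambda(p)=s_g(p,1)\qquad\text{and}\qquad\sigma(p,j)=s_g(p,j+1)
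\end{equation}
\end{definition}

All of these functions have finite support, so the definitions make sense.

\begin{proposition}\label{bijection}
The maps $\Phi$ and $\Psi$ are inverse bijections.
\end{proposition}

\begin{proof}
Neither map changes the skeleton, and the two operations on lamps and settings undo one another. Now apply lemma \ref{determined}.
\end{proof}

\begin{example}
Let $m=2$, and let $\lambda$ have a single lit lamp, at the point $0$. All settings of the identity are $0$, and its dial $(0,1)$ has the empty address:
\begin{equation*}
1=\iota_{0000}[\iota_{0001},\,\iota_{001},\,\iota_{01},\,\iota_1]
\end{equation*}
Turning this dial as in the first row of example \ref{two} gives:
\begin{equation*}
\Phi(\lambda,1)=\iota_{0000}[\iota_{0001}\wedge\iota_{001},\;\iota_{01}\wedge\iota_1]
\end{equation*}
\end{example}

Intuitively, $\Phi$ and $\Psi$ are Lipschitz because each setting travels only a bounded distance along its stalk. Multiplication by a generator may create or destroy a dial near the top of a stalk, and this renumbers all of the dials below it. However, the rules \eqref{down} and \eqref{up} only ask which dial comes first and which dials are neighbors. Far from the root, the answers to these questions do not change.

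\section{The Proof of the Main Theorem}

Fix an element $x\in G$, together with partitions such that $x\circ\iota_{\alpha_i}=\iota_{\beta_i}$. We shall compare the dials of $g$ and $gx$, for an arbitrary $g\in G$.

\begin{terminology}
The address $\beta_i\gamma$ in $g$ and the address $\alpha_i\gamma$ in $gx$ are said to \emph{match}, and to have \emph{level} $|\gamma|$. They are \emph{deep} if $|\gamma|\geq 3m$. An address that is not deep is \emph{shallow}.
\end{terminology}

By equation \eqref{match}, matching addresses hold the same tree. Any extension of a deep address is deep. The shallow addresses in $g$ form a finite set that does not depend on $g$, and the same is true for $gx$.

\begin{lemma}\label{neighbors}\
\begin{enumerate}
\item At matching addresses of level at least $m$, the node is active in $g$ if and only if it is active in $gx$. In this case the two dials have the same base point and the same setting.
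\item Suppose that dial $(p,j)$ of $g$ and dial $(p,j')$ of $gx$ have matching deep addresses. Then $j=1$ if and only if $j'=1$. Furthermore:
\begin{equation*}
\begin{aligned}
s_g(p,j+1)&=s_{gx}(p,j'+1)\\
s_g(p,j-1)&=s_{gx}(p,j'-1)\qquad(\text{if }j>1)
\end{aligned}
\end{equation*}
\end{enumerate}
\end{lemma}

\begin{proof}
Let $v=g_{\beta_i\gamma}=(gx)_{\alpha_i\gamma}$, where $|\gamma|\geq m$. By observation \ref{complete}, the tree $v$ determines whether this node is complete, and if so it determines the dial.

Suppose that $v$ lies $d$ steps below the top of its stalk, so that its address ends in exactly $d$ zeros. Then $v$ lies on the stalk of the core if and only if $d$ is at least the residue of $h(v)+d$ modulo $m$. If $\gamma$ ends in $m$ zeros, this holds in both $g$ and $gx$. If not, then $\gamma$ contains a $1$, and $d$ has the same value in $g$ and $gx$. This proves (1).

For (2), the next dial down is determined by $v$, which gives the first equation. Next, $j>1$ if and only if we can reach an active node by deleting between $1$ and $2m$ zeros from the end of the address. In that case, the nearest such node holds dial $(p,j-1)$. The same is true for $j'$. Since $|\gamma|\geq 3m$, the addresses in question match and have level at least $m$. The remaining claims therefore follow from (1).
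\end{proof}

In particular, the deep dials of $g$ and $gx$ come in matching pairs. The following lemma says that only these dials matter.

\begin{lemma}\label{local}
There is a finite set $E\subset F$, not depending on $g$, with the following property. Suppose that $\sigma$ and $\sigma'$ have finite support, and that:
\begin{equation*}
\sigma(p,j)=\sigma'(p,j')
\end{equation*}
whenever dial $(p,j)$ of $g$ and dial $(p,j')$ of $gx$ have matching deep addresses. Then:
\begin{equation*}
g[\sigma]=gfe\qquad\text{and}\qquad(gx)[\sigma']=gfxe'
\end{equation*}
for some $e,e'\in E$ and some $f\in F$ that fixes $t_\beta$ for every shallow address $\beta$ in $g$.
\end{lemma}

\begin{proof}
By theorem \ref{reset}, we may turn the dials in any order. We use two stages.

In the first stage we turn the deep dials. Only finitely many matching pairs need to be turned, and we take them in order of decreasing level, turning both members of a pair at the same time. By proposition \ref{turn}(3), each dial is still at its original address when we come to it.

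Suppose that just before one of these steps, our two elements are $\hat g$ and $\hat gx$. The two dials then sit at matching addresses, which hold the same tree, and they are turned to the same setting. So this tree is rebracketed in the same way in both elements. Afterwards, the node at each $\beta_i$ in the first element still equals the node at $\alpha_i$ in the second. That is, the two elements still differ by right-multiplication by $x$.

At the end of the first stage we therefore have $gf$ and $gfx$ for some $f\in F$. Here $f$ is a product of elements supported in the interiors of intervals $I_\delta$, where $\delta$ is deep. If $t_\beta$ lies in the interior of $I_\delta$, then $\beta$ extends $\delta$. Hence $f$ fixes $t_\beta$ for every shallow $\beta$.

In the second stage we turn the dials that were originally shallow. None of their addresses extends a deep address, so they have not yet moved. We treat the two elements separately, and in each one we take the dials in order of decreasing length of address. Once again, each dial is at its original address when we come to it.

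There is at most one such turn for each shallow address. By observation \ref{rebracket}, it multiplies by an element of $F$ that is determined by this address and by two bracketings of $2m+1$ letters. Only finitely many products can arise in this way, and we let $E$ be the set of all of them.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
A map $\Theta$ between finitely generated groups is Lipschitz provided that, for each generator $y$, the elements $\Theta(w)^{-1}\Theta(wy)$ form a finite set as $w$ varies. By proposition \ref{bijection}, it suffices to check this condition for $\Phi$ and for $\Psi$. There are three cases.

\emph{Case 1}:\quad We compare $\Phi(\lambda,g)=g[\sigma]$ with $\Phi(\lambda,gx)=(gx)[\sigma']$, where $x$ is a generator of $G$.

Consider a matching pair of deep dials with base point $p$. By lemma \ref{neighbors}(2), either both are first dials, or else the dials above them have the same setting. In both situations, rule \eqref{down} gives them the same new setting. By lemma \ref{local}:
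\begin{equation*}
\Phi(\lambda,g)^{-1}\,\Phi(\lambda,gx)=e^{-1}xe'
\end{equation*}
and this lies in the finite set $E^{-1}xE$.

\emph{Case 2}:\quad We compare $\Phi(\lambda,g)=g[\sigma]$ with $\Phi(\lambda',g)=g[\sigma']$, where $\lambda$ and $\lambda'$ differ only at $g(0)$ and $g(1/2)$.

Let $x$ be the identity, with both partitions equal to $\{I_0,I_1\}$. An address is then deep if and only if its length is at least $3m+1$. The functions $\sigma$ and $\sigma'$ can differ only at the first dials of $g(0)$ and $g(1/2)$. By observation \ref{first}, the addresses of these dials have length at most $3m-1$, so they are shallow. Lemma \ref{local} applies, and shows that $\Phi(\lambda,g)^{-1}\Phi(\lambda',g)$ lies in the finite set $E^{-1}E$.

\emph{Case 3}:\quad We compare $\Psi(g)=(\lambda,g[\sigma])$ with $\Psi(gx)=(\lambda',(gx)[\sigma'])$, where $x$ is a generator of $G$.

By lemma \ref{neighbors}(2), rule \eqref{up} gives the same new setting to matching deep dials. With the notation of lemma \ref{local}, we obtain:
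\begin{equation*}
\Psi(g)^{-1}\,\Psi(gx)=\bigl((\lambda^{-1}\lambda')\circ gfe,\;\;e^{-1}xe'\bigr)
\end{equation*}
where $\lambda^{-1}\lambda'$ is computed pointwise in $K$. The second coordinate lies in a finite set. Since $K$ is finite, it remains to show that the support of the first coordinate lies in a fixed finite subset of $D$.

Suppose that $\lambda(p)\neq\lambda'(p)$, and let $\beta$ be the address of dial $(p,1)$ of $g$. If $\beta$ were deep, then by lemma \ref{neighbors} this dial would match dial $(p,1)$ of $gx$, and the two would have the same setting. This would give $\lambda(p)=\lambda'(p)$. So $\beta$ is shallow, and $f$ fixes $t_\beta$. Since $p=g(t_\beta)$, we have:
\begin{equation*}
(gfe)^{-1}(p)=e^{-1}(t_\beta)
\end{equation*}
There are only finitely many choices for $e$ and $\beta$, which completes the proof.
\end{proof}

\section{Consequences}

We first check that the groups in theorem \ref{main} really are different from one another.

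\begin{corollary}\label{notrigid}
None of the groups $F$, $T$ and $V$ is quasi-isometrically rigid. In fact, the groups:
\begin{equation*}
G,\qquad(\ZZ/2)\wr_DG,\qquad(\ZZ/3)\wr_DG,\qquad(\ZZ/5)\wr_DG,\qquad\ldots
\end{equation*}
with one lamplighter group for each prime, are all quasi-isometric, and no two of them are virtually isomorphic.
\end{corollary}

\begin{proof}
Let $K$ be trivial or of prime order $\ell$. Let $H$ be a finite-index subgroup of $K\wr_DG$, and let $M$ be the kernel of the projection $H\to G$.

A finite-index subgroup of $G$ has no nontrivial normal torsion subgroup. For $F$ this is because $F$ is torsion-free, and for $T$ and $V$ it is because they are simple and contain $F$. Hence $M$ is the largest normal torsion subgroup of $H$.

It follows that any finite normal subgroup $N$ of $H$ lies in $M$, and that $M/N$ is the largest normal torsion subgroup of $H/N$. This group is trivial if $K$ is trivial, and is an infinite $\ell$-group otherwise. Thus $H/N$ determines $K$.
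\end{proof}

Thompson's groups have type $\mathrm{F}_\infty$ \cite{Bro}, and this property is a quasi-isometry invariant \cite{Alo}. Taking $G=T$ therefore gives a finitely presented counterpart to the examples of Le Boudec:

\begin{corollary}
There are quasi-isometric groups of type $\mathrm{F}_\infty$ such that one is simple and the other has an infinite abelian normal subgroup.\quad\qedsymbol
\end{corollary}

Since $T$ contains a nonabelian free group, it is not amenable. So the existence of an infinite amenable normal subgroup is not a quasi-isometry invariant, even for finitely presented groups.

Finally, let $\QI(G)$ denote the group of quasi-isometries $G\to G$, where two are identified if they are a bounded distance apart.

\begin{corollary}
For every finite group $Q$, the group $\QI(G)$ contains the unrestricted product $Q^{\NN}$. In particular, uncountably many elements of $\QI(G)$ are not induced by abstract commensurations.
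\end{corollary}

\begin{proof}
Choose $K$ large enough that $Q$ acts faithfully on the set $K\setminus\{1\}$, and let $Q$ fix $1\in K$. By theorem \ref{main}, we may replace $G$ with $K\wr_DG$.

An element $\pi\in Q^{D\setminus\{0\}}$ acts on pairs $(\lambda,g)$ by applying $\pi(p)$ to the lamp at $p$, for each $p\neq0$. This is an automorphism of the Cayley graph for our generating set.

If $\pi$ is nontrivial, choose $p\neq0$ and a function $\lambda$ supported at $p$ that is moved by $\pi$. For $w=(\lambda,g)$, the element $w^{-1}\pi(w)$ consists of a single lit lamp at $g^{-1}(p)$. As $g$ varies we obtain infinitely many different elements, so $\pi$ is not a bounded distance from the identity.

The last statement holds because a finitely generated group has only countably many abstract commensurations.
\end{proof}

\section{Open Problems}

Theorem \ref{main} does not classify the groups that are quasi-isometric to $F$. All of our examples surject onto $F$ with locally finite kernel, which suggests the following:

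\begin{question}
Is every finitely generated torsion-free group that is quasi-isometric to $F$ virtually isomorphic to $F$?
\end{question}

Our construction also depends on the lamps being finite, since a dial has only finitely many settings. It therefore says nothing about the following:

\begin{question}
Is $F$ quasi-isometric to $\ZZ\wr_DF$, to $F\times\ZZ$, or to $T$?
\end{question}

\end{document}
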